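\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{definition}{Definition}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\eop}{\hfill$\square$\medskip}
\newcommand{\step}[1]{\medskip\noindent{\bf #1.}}

\begin{document}

\title{\bf Nonsmooth Length Minimizers of Generic Sub-Riemannian Structures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The length minimizers of a generic sub-Riemannian structure of rank at least
three are known to be smooth. We settle the remaining case of rank two, showing
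that on $\R^n$, $n\geq 3$, generic smoothness holds only for $n=3$. For every
$n\geq 4$ there is an open set of structures having a minimizer of class
$\C^{1,1/2}$ and no better, and for $n\geq 8$ this behavior is generic.
In each dimension, a condition on Lie brackets decides which case occurs for a
generic structure.

For $n\geq 33$, a generic structure also has minimizers which branch, and whose
curvature jumps at an interior point. As a special case of the construction we
obtain a polynomial structure of step four on $\R^3$ with a minimizer which is
not of class $\C^2$.
\end{abstract}

\section{Introduction}
\label{s:1}

Let $X,Y$ be smooth, pointwise linearly independent vector fields on $\R^n$,
$n\geq 3$, and consider the control system
\begin{equation}\label{cs}
\dot q~=~u_1(t)\,X(q)+u_2(t)\,Y(q).
\end{equation}
Its Lipschitz trajectories are called admissible curves, and their length is
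$\int|u(t)|\,dt$. Locally, every sub-Riemannian structure of rank two has this
form. By a {\bf minimizer} we mean an admissible curve, parameterized by arc
length on a compact interval, which is shortest among all admissible curves with
the same endpoints. We call $\F_n$ the space of all such pairs $(X,Y)$, with
the Whitney $\C^\infty$ topology. This is a Baire space. A subset is
{\bf generic} if it contains a countable intersection of open dense sets.

For a generic structure of rank three or more, no minimizer is abnormal, and
hence all minimizers are smooth \cite{AG, CJT}. In rank two this argument
breaks down, because abnormal minimizers cannot be removed by a perturbation
\cite{LS, M}. We address the resulting question.
\begin{itemize}
\item[{\bf (Q)}] {\it Are all minimizers of a generic sub-Riemannian structure
of rank two smooth?}
\end{itemize}

We use the bracket $[V,W]=DW\,V-DV\,W$, set $Z\doteq[X,Y]$, and abbreviate
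$XZ=[X,Z]$, $XYZ=[X,[Y,Z]]$, and so on. For a point $q$ and a row vector $p$, let
\begin{equation}\label{Mdef}
h_V(q,p)\,\doteq\,p\cdot V(q),\qquad\qquad
M(q,p)\,\doteq\,\begin{pmatrix}h_{XXZ}&h_{XYZ}\\ h_{YXZ}&h_{YYZ}\end{pmatrix}.
\end{equation}
By the Jacobi identity, $M$ is symmetric.

\begin{definition}
A covector $(q,p)$ with $p\neq 0$ is {\bf degenerate} if
\begin{equation}\label{deg}
h_X=h_Y=h_Z=h_{XZ}=h_{YZ}=0,\qquad\qquad \det M=0 .
\end{equation}
A {\bf cusp minimizer} is a minimizer $\gamma\in\C^{1,1/2}([0,L])$ which is
smooth on $\,]0,L]$, but does not lie in $\C^{1,\alpha}([0,L])$ for any
$\alpha>1/2$.
\end{definition}

Our first result answers {\bf (Q)} in every dimension.

\begin{theorem}\label{t:1}
For each $n\geq 3$ there is a generic set $\M\subset\F_n$ on which the following
alternative holds. If $(X,Y)\in\M$ has no degenerate covector, all of its
minimizers are smooth. Otherwise, it has a cusp minimizer. Moreover:
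\begin{itemize}
\item[(i)] If $n=3$, all minimizers of every pair in $\M$ are smooth.
\item[(ii)] If $4\leq n\leq 7$, there is a nonempty open set of pairs whose
minimizers are all smooth, and a nonempty open set of pairs having a cusp
minimizer.
\item[(iii)] If $n\geq 8$, for every pair in $\M$ the initial points of cusp
minimizers are dense in $\R^n$.
\end{itemize}
\end{theorem}

A cusp minimizer is singular at an endpoint. In higher dimension, interior
singularities are generic as well.

\begin{theorem}\label{t:2}
Let $n\geq 33$. For a generic pair $(X,Y)\in\F_n$, and for every point $\bar q$
outside a closed set of measure zero, there exist $T>0$ and two minimizers
$\gamma_1,\gamma_2\in\C^{1,1}([-T,T])$ with $\gamma_1(0)=\gamma_2(0)=\bar q$,
such that
\begin{itemize}
\item[(i)] the second derivative of $\gamma_1$ has a jump at $t=0$,
\item[(ii)] $\gamma_1(t)=\gamma_2(t)$ for $t\leq 0$, while
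$\gamma_1(t)\neq\gamma_2(t)$ for $t>0$.
\end{itemize}
\end{theorem}

Both theorems rely on the minimality of two model curves, which survives all
perturbations of higher order. Write
$q=(x,y,z)\in\R\times\R\times\R^{n-2}$. Given $a>1$, we assign to the monomial
$x^iy^kz^\beta$ the {\bf weight} $i+ka+|\beta|(a+1)$. The assumptions are:
\begin{itemize}
\item[{\bf (A1)}] {\it Near the origin, the plane spanned by $X,Y$ is also spanned by
$$\partial_x+A(x,y,z)\cdot\partial_z\,,\qquad\quad\partial_y\,,$$
where $A=(A_1,\ldots,A_{n-2})$ is smooth and $A(x,0,z)\equiv 0$. At the origin
these two vectors are orthonormal for the sub-Riemannian metric.}
\item[{\bf (A2)}] {\it One has $A_1=P(x,y)+G(x,y,z)$, where every monomial in
the Taylor series of $G$ at the origin has weight $>w$, and one of two cases holds:
$$\begin{array}{llll}
\hbox{\rm (C)}\qquad & a=3/2,\quad& w=9/2,\quad& P=\tfrac13y^3-x^3y,\\[2mm]
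\hbox{\rm (B)}& a=2,& w=8,& P=\tfrac14y^4-\tfrac12x^4y^2.
\end{array}$$}
\end{itemize}
In case (C) we set $\vp_0(x)=x^{3/2}$ and $I_\ve=[0,\ve]$. In case (B) we
fix any two signs $s_-,s_+\in\{-1,1\}$, and set $\vp_0(x)=s_\pm x^2$ for
$\pm x\geq 0$, and $I_\ve=[-\ve,\ve]$.

\begin{proposition}\label{p:1}
Under the assumptions {\bf (A1)-(A2)} there is an admissible curve
$x\mapsto\bigl(x,\vp(x),\psi(x)\bigr)$ through the origin, with
\begin{equation}\label{phi}
\vp(x)\,=\,\vp_0(x)\,\chi_\pm\bigl(\sqrt{|x|}\bigr)\quad\hbox{for}~\pm x\geq 0,
\qquad\chi_\pm~\hbox{smooth},\quad\chi_\pm(0)=1,
\end{equation}
whose restriction to $I_\ve$ is the unique shortest curve between its endpoints,
for all $\ve>0$ small enough. In case {\rm (C)} only $x\geq0$ is considered.
\end{proposition}

For example, if on $\R^3$ we take
\begin{equation}\label{ex3}
X=\partial_x+\Bigl(\frac{y^3}{3}-x^3y\Bigr)\partial_z\,,\qquad\qquad Y=\partial_y\,,
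\end{equation}
then $x\mapsto\bigl(x,\,x^{3/2},\,-\frac4{33}x^{11/2}\bigr)$, $x\in[0,\ve]$,
is a shortest curve. Its curvature is unbounded.

The smoothness of sub-Riemannian minimizers was a longstanding problem, see
\cite[Problem~II]{A}. Corners were ruled out in \cite{LM} for a class of
structures, and in \cite{HL} in general. Minimizers are of class $\C^1$ for
structures of rank two and step at most four \cite{BCJPS}, and for analytic
structures in dimension three \cite{BFPR}. The example (\ref{ex3}) satisfies both
hypotheses, so neither result can be improved beyond $\C^{1,1/2}$.

The closest earlier work is \cite{C7}, where the first nonsmooth minimizers were
found. They are curves $y=x^{m/2}$, with $m\geq 5$ odd, for the structure on $\R^3$
with $A=(y^2-x^m)^2$. These curves are of class $\C^2$, a threshold further studied
in \cite{S}. Examples with interior singularities and branching are given in
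\cite{RSS}. Up to a change of coordinates, our model (B) is the member $m=4$
of the family in \cite{C7}. To our knowledge, none of the earlier examples was
shown to persist under arbitrary small perturbations, so they leave {\bf (Q)} open.
The model (C) is of a different kind. Its endpoint constraint has no definite sign,
but its codimension is low enough that it occurs stably in dimension four.

Our approach is adapted from Bressan and Nguyen \cite{BN}, who study generic
shocks for controlled balance laws. They describe a singular event by a system of
equations along characteristics, perturb the data by Taylor monomials so as to get
a triangular Jacobian, and compare the number of equations with the number of
variables. They also show that optimal solutions can be singular in a stable way.
Here abnormal extremals take the place of characteristics, and the relevant system
has seven equations in $2n$ variables. It is overdetermined for $n=3$. For
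$n\geq 4$ it has stable solutions, and the main task is to prove that they
produce minimizers.

We do not claim that the dimension $33$ is optimal, and we do not decide whether
all minimizers of a generic structure are of class $\C^1$.

Assuming Proposition~\ref{p:1}, we prove Theorem~\ref{t:1} in Section~\ref{s:2}
and Theorem~\ref{t:2} in Section~\ref{s:3}. The proposition itself is proved in
Section~\ref{s:4}, which can be read independently.

\section{Proof of Theorem~\ref{t:1}}
\label{s:2}

Steps 1--2 treat pairs without degenerate covectors, following the dynamical point
of view of \cite{BCJPS, ZZ}. Steps 3--5 produce cusp minimizers, and Steps 6--8
contain the transversality argument.

\step{1} Assume that there is no degenerate covector, and let $\gamma$ be a
minimizer with control $u$, $|u|=1$. Call $\vec X=(X,-p\,DX)$ and
$\vec Y=(Y,-p\,DY)$ the Hamiltonian lifts, so that the derivative of $h_V$ along
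$\vec X$ is $h_{[X,V]}$. By the maximum principle \cite{ABB}, either $\gamma$ is a
normal geodesic, hence smooth, or it has a Lipschitz lift $\lambda=(\gamma,p)$ with
$$p\neq 0,\qquad\dot\lambda=u_1\vec X+u_2\vec Y,\qquad h_X(\lambda)=h_Y(\lambda)\equiv 0 .$$
Consider the second case, and set $\nu\doteq(h_{XZ},h_{YZ})$. Differentiating
$h_X,h_Y$ we find $h_Z\equiv 0$ along $\lambda$. Differentiating $h_Z$ and $\nu$ we then get
\begin{equation}\label{nu}
u\cdot\nu=0,\qquad\qquad\dot\nu=Mu\qquad\hbox{a.e.}
\end{equation}
Define the smooth vector field $\V\doteq\nu_2\vec X-\nu_1\vec Y$. On an interval
where $\nu\neq 0$ one has $\dot\lambda=\pm\V/|\nu|$, so $\lambda$ moves along one
orbit of $\V$. The sign is constant, because a minimizer is injective. Hence
$\gamma$ is smooth on this interval.

\step{2} Now let $\nu=0$ at $\lambda_0=\lambda(t_0)$. By assumption $M$ is
invertible near $\lambda_0$. By (\ref{nu}), $\nu$ cannot vanish on an interval
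close to $t_0$.

If $M(\lambda_0)$ were definite, the function $F=\nu^TM^{-1}\nu$ would satisfy
$\dot F=2\,u\cdot\nu+O(|\nu|^2)=O(|F|)$. This would force $\nu\equiv 0$ near $t_0$.
Therefore $\det M(\lambda_0)<0$.

Near $\lambda_0$, the set $\{\nu=0\}$ is a manifold of codimension two, consisting of
equilibria of $\V$. Along the orbits of $\V$ one has $\nu'=MJ\nu$, where
$J\nu=(\nu_2,-\nu_1)$. The matrix $MJ$ has eigenvalues $\pm\sqrt{-\det M}$, so
this manifold is normally hyperbolic. Call $\nu_\pm$ the components of $\nu$ along
the corresponding eigenvectors of $M(\lambda_0)J$. Then $\nu_+^2-\nu_-^2$ is strictly
increasing along nonconstant orbits near $\lambda_0$. Hence no interval close to
$t_0$ where $\nu\neq 0$ can have $\nu=0$ at both ends. It follows that $t_0$ is an
isolated zero of $\nu$.

On each side of $t_0$, the lift $\lambda$ thus follows an orbit which converges to
$\lambda_0$ in forward or in backward time. By normal hyperbolicity \cite{HPS}, such
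an orbit lies in the strong stable or in the strong unstable manifold of $\lambda_0$.
These are two smooth curves, tangent to independent vectors in the range of
$D\V(\lambda_0)$, which is spanned by $\vec X,\vec Y$. Their projections are smooth
regular admissible curves with different tangent lines at $\gamma(t_0)$. Hence
$\gamma$ is smooth up to $t_0$ from each side.

Finally, let $t_0$ be an interior time. The brackets of length $\leq 4$ span $\R^n$,
since a nonzero covector annihilating them would be degenerate. By \cite{HL}, a
minimizer of a bracket generating structure cannot have linearly independent left
and right derivatives. Both sides of $\gamma$ therefore lie on the same projected
curve, and by injectivity they lie on opposite halves. We conclude that $\gamma$ is smooth.

\step{3} For an arbitrary pair $(X,Y)$, consider the nine vector fields
\begin{equation}\label{B9}
(B_1,\ldots,B_9)\,\doteq\,(X,\,Y,\,Z,\,XZ,\,YZ,\,XXZ,\,XYZ,\,YYZ,\,XXXZ).
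\end{equation}
Call $B_j^\theta$ the same fields, computed for the rotated pair
$(X\cos\theta+Y\sin\theta,\;Y\cos\theta-X\sin\theta)$. A rotation preserves lengths,
leaves $Z$ unchanged, and conjugates the matrix $M$. Hence a covector with $|p|=1$ is
degenerate if and only if, for some $\theta$,
\begin{equation}\label{seven}
p\cdot B_j^\theta(q)\,=\,0,\qquad\qquad j=1,\ldots,7 .
\end{equation}
These are seven equations on the $2n$-dimensional manifold
$\R^n\times S^{n-1}\times S^1$. We say that a solution is {\bf regular} if
\begin{equation}\label{reg}
p\cdot B_8^\theta(q)\neq 0,\qquad p\cdot B_9^\theta(q)\neq 0,\qquad
Z(q)\notin\hbox{span}\bigl\{X(q),Y(q)\bigr\}.
\end{equation}

\step{4} We introduce coordinates near a given point $\bar q$. Choose a linear map
$\Lambda:\R^{n-2}\to\R^n$ whose range is complementary to the span of
$X(\bar q),Y(\bar q)$, and use the flows of $X,Y$ to define the chart
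\begin{equation}\label{chart}
(x,y,z)~\mapsto~e^{yY}e^{xX}(\bar q+\Lambda z).
\end{equation}
Then $Y=\partial_y$ everywhere, while $X=\partial_x$ on $\{y=0\}$. A unique combination
of $X,Y$ has the form $\widehat X=\partial_x+A\cdot\partial_z$, and it coincides with $X$
on $\{y=0\}$. Hence {\bf (A1)} holds. The Taylor coefficients
\begin{equation}\label{Vik}
V_{ik}(z)\,\doteq\,\frac1{i!\,k!}\,\partial_x^i\partial_y^kA(0,0,z),\qquad i\geq 0,~k\geq 1,
\end{equation}
are vector fields on a neighborhood of the origin in $\R^{n-2}$.

Any function $S(z)$ with $S(0)=0$ and $\nabla S(0)\neq 0$ can be taken as the first
of a new set of $z$-coordinates. This preserves {\bf (A1)}, and the coefficient of
$x^iy^k$ in the new function $A_1$ is $\nabla S\cdot V_{ik}$.

\step{5} We claim that, if $(\bar q,p,\theta)$ is a regular solution, then a cusp
minimizer starts at $\bar q$.

After a rotation we can take $\theta=0$. Replacing $X$ by $-X$ changes the sign of the
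ratio $h_{XXXZ}/h_{YYZ}$. Multiplying both fields by $c>0$ multiplies this ratio by
$c$. Neither operation changes the shortest curves. Rescaling $p$ as well, we can thus assume
\begin{equation}\label{norm}
h_{YYZ}=-2,\qquad h_{XXXZ}=6\qquad\hbox{at}~(\bar q,p).
\end{equation}

The nine numbers $p\cdot B_j(\bar q)$ do not change if $X$ is replaced by $\widehat X$.
Indeed, since $\widehat X(\bar q)=X(\bar q)$, corresponding brackets at $\bar q$ differ by a
combination of shorter brackets. This settles $j\leq 8$. For $B_9=\ad_X^4Y$, write
$\widehat X=X+yU$, where $U$ is a combination of $X,Y$. On $\{y=0\}$ one has
$[yU,V]=-dy(V)\,U$ for every field $V$, and $X$ is tangent to this hypersurface. By
induction, on $\{y=0\}$ the difference $\ad_{\widehat X}^kY-\ad_X^kY$ is a combination of
$X$ and of the fields $\ad_X^jY$, $j<k$. For $k=4$ all of these are annihilated by $p$.

We have $[\widehat X,Y]=-A_y\cdot\partial_z$. On fields of the form $V\cdot\partial_z$, the
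operator $\ad_Y$ acts as $\partial_y$, while along $\{y=0\}$ the operator $\ad_{\widehat X}$ acts
as $\partial_x$. Since $p$ annihilates $\partial_x$ and $\partial_y$, we regard it as a
covector on $\R^{n-2}$. At $z=0$, the relations (\ref{seven}) and (\ref{norm}) become
$$pV_{01}=pV_{11}=pV_{21}=pV_{02}=pV_{12}=0,\qquad pV_{03}=\tfrac13,\qquad pV_{31}=-1 .$$
By (\ref{reg}) we have $V_{01}(0)\neq 0$. Straightening this field, we find a function $S$ with
$S(0)=0$, $\nabla S(0)=p$ and $\nabla S\cdot V_{01}\equiv 0$. Take $S$ as the new
coordinate $z_1$. For $a=3/2$, the monomials divisible by $y$ with weight $\leq 9/2$ are
$$y,\quad xy,\quad x^2y,\quad x^3y,\quad y^2,\quad xy^2,\quad y^3,\quad yz_j\,.$$
Therefore {\bf (A2)} holds, in case (C).

Parameterize the curve of Proposition~\ref{p:1} by arc length $t$. Its velocity is a
smooth function of the position and of $\vp'$. By (\ref{phi}), the curve is of class
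$\C^{1,1/2}$ and is smooth for $t>0$. Since $y(t)=(1+o(1))\,t^{3/2}$, it is a cusp minimizer.

\step{6} We show that the map sending the 4-jet of $(X,Y)$ at a point to the values
of the fields (\ref{B9}) is a submersion into $(\R^n)^9$. Choose affine coordinates
$(q_1,\ldots,q_n)$ centered at the point, with $X(0)=\partial_1$ and $Y(0)=\partial_2$. Consider
$$X^\mu=X+\mu',\qquad\qquad
Y^\mu=Y+\mu''+\sum_{(i,j)}\mu_{ij}\,\frac{q_1^{i+1}q_2^j}{(i+1)!\,j!}\,,$$
where all parameters lie in $\R^n$, and the sum runs over $i+j\leq 2$ and $(i,j)=(3,0)$.
For these indices, the fields $\ad_X^i\ad_Y^jZ$ are precisely $B_3,\ldots,B_9$. At the origin,
$$\ad_X^i\ad_Y^jZ~=~\partial_1^i\partial_2^j(\partial_1Y-\partial_2X)
+\hbox{terms with derivatives of order $\leq i+j$.}$$
If brackets are ordered by length, the Jacobian with respect to $\mu$ at $\mu=0$ is thus
block triangular, with identity blocks on the diagonal. This proves the claim. It also
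holds for the fields $B^\theta_j$, because a rotation acts on jets as a linear isomorphism.

\step{7} Let $\Omega\subset(\R^n)^9$ be the open set where the first two vectors
are independent. Consider the map
$$\Phi(q,p,\theta)\,\doteq\,\bigl(B_1^\theta(q),\ldots,B_9^\theta(q),\,p\bigr)~\in~\Omega\times S^{n-1}.$$
In the target, the equations (\ref{seven}) define a closed submanifold $N_0$ of
codimension $7$. The subsets of $N_0$ where one of the three conditions (\ref{reg}) fails
are closed submanifolds $N_1,N_2,N_3$, of codimension $8$, $8$ and $n+4$ in the target.

Call $\M_k$ the set of pairs for which $\Phi$ is transversal to $N_0,\ldots,N_3$ at all
points with $|q|\leq k$. By compactness, $\M_k$ is open. To prove density, add to $X$ and $Y$
small polynomial fields of degree $\leq 4$, multiplied by a cutoff function equal to $1$
for $|q|\leq k+1$. By Step 6, as a function of $(q,p,\theta)$ and of the coefficients, $\Phi$
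is a submersion for $|q|<k+1$. The parametric transversality theorem \cite{GG} yields a
pair in $\M_k$ for almost every small choice of the coefficients. Hence the set
$\M\doteq\bigcap_k\M_k$ is generic.

Let $(X,Y)\in\M$, and call $\Sigma$ the set of solutions of (\ref{seven}). If $n=3$, then
$2n<7$ and $\Sigma$ is empty. By Steps 1--2 this proves (i). If $n\geq 4$, then $\Sigma$ is
either empty or a manifold of dimension $2n-7$. The solutions which are not regular lie in
three submanifolds of smaller dimension, so the regular ones are dense in $\Sigma$. Together
with Steps 1--2 and 5, this proves the alternative stated in the theorem.

If $n\geq 8$, for every $q$ and $\theta$ the seven linear equations (\ref{seven}) have a
solution $p\neq 0$. Thus $\Sigma$ projects onto $\R^n$, and (iii) follows.

\step{8} It remains to prove (ii). Take $Y=\partial_y$ and
$X=\partial_x+\sum_jA_j(x,y)\partial_{z_j}$, where $\partial_yA_1,\ldots,\partial_yA_{n-2}$
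are the first $n-2$ of the polynomials
$$1,\qquad x,\qquad y,\qquad xy,\qquad x^2-y^2 .$$
For fixed $p$, the function $h_Z$ is a harmonic polynomial in $(x,y)$ of degree $\leq 2$, with gradient
$\nu$ and Hessian $M$. If (\ref{deg}) holds, the symmetric matrix $M$ has zero trace and zero
determinant, so $M=0$. The polynomial then vanishes identically, and together with $h_X=h_Y=0$ this gives $p=0$.
Hence this pair has no degenerate covector. Since $S^{n-1}$ is compact, the jets admitting a
degenerate covector form a closed set, so the same holds for all pairs in a Whitney
neighborhood. By Steps 1--2, all their minimizers are smooth.

Next, for any $n\geq 4$, take
\begin{equation}\label{ex4}
X=\partial_x+\Bigl(\frac{y^3}3-x^3y+xyz_1\Bigr)\partial_{z_1}+y\,\partial_{z_2}\,,
\qquad\qquad Y=\partial_y\,.
\end{equation}
Writing $p=(p_x,p_y,p_1,p_2,\ldots)$, we compute
$$h_Z=-p_1(y^2-x^3+xz_1)-p_2,\qquad h_{XZ}=-p_1\bigl(z_1-3x^2-\tfrac23xy^3\bigr),\qquad h_{YZ}=-2p_1y,$$
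$$h_{XXZ}=p_1\bigl(6x+O(|q|^3)\bigr),\qquad h_{XYZ}=2p_1xy^2,\qquad h_{YYZ}=-2p_1 .$$
Hence $q=0$, $p=dz_1$, $\theta=0$ is a regular solution. At this point the linear parts of the
left hand sides of (\ref{seven}) are
$$p_x,\quad p_y,\quad -p_2,\quad -z_1,\quad -2y,\quad 6x,\quad -2\theta .$$
They are independent. By the implicit function theorem, every pair close to (\ref{ex4})
has a regular solution, and by Step 5 it has a cusp minimizer.
\eop

\begin{remark}{\rm
By Steps 1--2, all minimizers of a structure of rank two and step $\leq 3$ are smooth. In
rank two, the step of the example (\ref{ex3}) is thus the lowest possible.

If in Step 8 we use instead the polynomials $1,x,y,x^2,y^2,x^3$, we obtain a Carnot group of
dimension $8$ and step $5$. At the origin, the covector with $p_x=p_y=0$ for which $h_Z=x^3-y^2$
gives a regular solution. Hence this group has a cusp minimizer.}
\end{remark}

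\section{Proof of Theorem~\ref{t:2}}
\label{s:3}

\step{1} Given $\bar q$, use the chart (\ref{chart}) with $\Lambda z=(0,0,z)$, provided that the
first two components of $X(\bar q),Y(\bar q)$ form an invertible matrix. Among the fields
(\ref{Vik}), sixteen satisfy $i+2k\leq 8$. Six of these satisfy $i+2k\leq 5$, namely
$$(U_1,\ldots,U_6)\,\doteq\,(V_{01},V_{11},V_{21},V_{31},V_{02},V_{12}).$$
We call $\bar q$ a {\bf free point} if the chart is defined and the $16+15=31$ vectors
\begin{equation}\label{31}
V_{ik}(0),\quad i+2k\leq 8,\qquad\qquad[U_j,U_l](0),\quad 1\leq j<l\leq 6,
\end{equation}
are linearly independent in $\R^{n-2}$.

The vectors (\ref{31}) are rational functions of a finite jet of $(X,Y)$ at $\bar q$. When
$n\geq 33$ they are independent for some jet. Indeed, if $Y=\partial_y$ and
$X=\partial_x+\sum x^iy^kV_{ik}(z)\cdot\partial_z$, the chart at the origin is the identity, so the
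fields $V_{ik}$ can be assigned at will. Take as $U_1,\ldots,U_6$ the generators of the free
nilpotent group of step two on $\R^{21}$, and let the other ten fields be constant, in ten
further coordinate directions.

The jets at points which are not free thus lie in a proper algebraic set. This set is closed, and is a finite
union of submanifolds of positive codimension. By Thom's theorem \cite{GG}, the jet extension
of a generic pair is transversal to all of them. For such a pair, every point outside a closed
set of measure zero is free.

\step{2} Let $\bar q$ be a free point. Choose a covector $p$ on $\R^{n-2}$ with
$$pV_{04}(0)=\tfrac14,\qquad\qquad pV_{42}(0)=-\tfrac12,$$
which annihilates the other $29$ vectors in (\ref{31}). After a change of the $z$-coordinates,
we can assume that $U_1$ is constant. There exists a symmetric bilinear form $H$ such that
\begin{equation}\label{H}
H\bigl(U_j(0),\,\cdot\,\bigr)\,=\,-p\,DU_j(0),\qquad\qquad j=1,\ldots,6 .
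\end{equation}
Indeed, the vectors $U_j(0)$ are independent, and the only compatibility conditions are
$p\,DU_jU_l=p\,DU_lU_j$ at the origin. These hold because $p\cdot[U_j,U_l](0)=0$.

Set $S(z)\doteq p\cdot z+\frac12H(z,z)$. By (\ref{H}), each function $\nabla S\cdot U_j$ vanishes
at the origin together with its gradient. Since $U_1$ is constant, $\nabla S\cdot U_1$ is affine, and hence
identically zero.

For $a=2$, a monomial $x^iy^kz^\beta$ with $k\geq 1$ has weight $\leq 8$ in three cases only:
$$|\beta|=0,~~i+2k\leq 8;\qquad|\beta|=1,~~i+2k\leq 5;\qquad|\beta|=2,~~(i,k)=(0,1).$$
Taking $S$ as the new coordinate $z_1$, we see that the part of $A_1$ with weight $\leq 8$ is
$\frac14y^4-\frac12x^4y^2$. Hence {\bf (A1)-(A2)} hold, in case (B).

\step{3} Apply Proposition~\ref{p:1} with $(s_-,s_+)=(-1,1)$ and with $(s_-,s_+)=(-1,-1)$. In
Section~\ref{s:4} the two halves of each curve are constructed separately, so we can use the same
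left half for both. Parameterize by arc length, with $t=0$ at $\bar q$, and restrict to a common
small interval $[-T,T]$. This yields two minimizers $\gamma_1,\gamma_2$ which coincide for $t\leq 0$. By
(\ref{phi}) they are of class $\C^{1,1}$, and their second derivatives have one-sided limits at $t=0$.
Their $y$-components are $(1+o(1))\,t|t|$ and $-(1+o(1))\,t^2$, respectively. This proves (i) and (ii).
\eop

\section{Minimality of the model curves}
\label{s:4}

This section contains the proof of Proposition~\ref{p:1}. We say that a smooth function has
{\bf order} $\geq k$ if all monomials in its Taylor series at the origin have weight $\geq k$.
By Taylor's formula, it is then a finite sum of such monomials multiplied by smooth functions.
A derivative in $y$ or in $z$ lowers the order by at most $a$ or $a+1$, respectively. All weights are
multiples of $1/2$, so $G$ has order $\geq w+\frac12$. We set
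$$b\,\doteq\,w-2a,$$
so that $b=3/2$ in case (C) and $b=4$ in case (B). The two cases are treated together in Steps 1--4.

\step{1} We construct the curve, together with a row vector $p(x)\in\R^{n-2}$, by solving
\begin{equation}\label{abn}
\psi'=A(x,\vp,\psi),\qquad p'=-p\,A_z(x,\vp,\psi),\qquad p\,A_y(x,\vp,\psi)=0,
\end{equation}
with $\psi(0)=0$ and $p(0)=e_1$. Call $N\doteq 2(w-a)+1$, and substitute
$$x=\pm\sigma^2,\qquad\vp=\sigma^{2a}\eta,\qquad\psi=\sigma^{2a+2}\zeta,\qquad p=e_1+\sigma^N\pi .$$
In case (C) only the plus sign is used. Below, $F_0,\ldots,F_3$ denote smooth functions. After the
substitution, $G_y$ is divisible by $\sigma^N$ and $G_z$ by $\sigma^{N-2}$. Divided by
$\sigma^{N-1}$, the last equation in (\ref{abn}) reads
$$P_y(\pm1,\eta)+\sigma F_0(\sigma,\eta,\zeta,\pi)\,=\,0 .$$
The number $\eta_0\doteq\vp_0(\pm1)$ is a simple root of $P_y(\pm1,\cdot)$. For $(\zeta,\pi)$ in a
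bounded set and $\sigma$ small, this determines $\eta$ as a smooth function of
$(\sigma,\zeta,\pi)$, equal to $\eta_0$ when $\sigma=0$. Since $A$ is divisible by $y$, the other two equations become
$$\sigma\frac{d\zeta}{d\sigma}=-(2a+2)\zeta\pm2\eta_0A_y(0)+\sigma F_1,\qquad\qquad
\sigma\frac{d\pi}{d\sigma}=-N\pi+F_2(\zeta)+\sigma F_3\,.$$
Regard these as an autonomous system for $(\sigma,\zeta,\pi)$, adding the equation $\dot\sigma=\sigma$.
On $\{\sigma=0\}$ there is an equilibrium, with the simple eigenvalue $1$ and the negative
eigenvalues $-(2a+2)$ and $-N$. Its unstable manifold is a smooth curve, which is locally a graph over $\sigma$.
This yields a $\C^1$ solution of (\ref{abn}), satisfying (\ref{phi}) and
\begin{equation}\label{psip}
\psi(x)=O(|x|^{a+1}),\qquad\qquad p(x)-e_1=O(|x|^{w-a+1/2}).
\end{equation}

In case (C), for $x<0$ we set $\vp_0=\vp=0$, $\psi=0$, $p=e_1$. By {\bf (A1)} the two differential
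equations in (\ref{abn}) remain valid, while $pA_y=O(|x|^3)$.

\step{2} Assume that the conclusion fails. Then, along a sequence $\ve\to 0$, there is a different
admissible curve $t\mapsto(x,y,z)(t)$, $t\in[t_-,t_+]$, with unit speed and with the same endpoints,
whose length $L$ does not exceed the length $L^*=O(\ve)$ of our curve. It stays within distance $O(\ve)$
of the origin. We shift time so that $x(0)=0$, taking $t_-=0$ in case (C). From now on, $C$ denotes a
constant independent of $\ve$, and $o(1)$ a quantity which tends to zero with $\ve$, uniformly in $t\in[t_-,t_+]$.

The functions
$$r(t)\,\doteq\,y(t)-\vp(x(t)),\qquad\qquad\delta(t)\,\doteq\,z(t)-\psi(x(t))$$
vanish at $t_\pm$, and we extend them by zero. Since
$\dot\delta=\bigl[A(x,y,z)-A(x,\vp,\psi)\bigr]\dot x$, applying Gronwall's lemma from $t_+$ when $t\geq 0$
and from $t_-$ when $t<0$ we obtain
\begin{equation}\label{del}
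|\delta(t)|~\leq~C\int_{|s|\geq|t|}|r(s)|\,ds .
\end{equation}

Identify an admissible velocity with its $(x,y)$-components. The metric is then a smooth positive definite
$2\times 2$ matrix $g(q)$, equal to the identity at the origin. Call $|\cdot|_*$ the norm given by
$g^*(x)\doteq g\bigl(x,\vp(x),\psi(x)\bigr)$, and define
$$\tau(x)\doteq\frac{(1,\vp'(x))}{|(1,\vp'(x))|_*},\qquad\omega=(\omega_1,\omega_2)\doteq g^*\tau,
\qquad v\doteq(\dot x,\dot y),$$
$$m(t)\doteq\bigl|v-\tau(x)\bigr|_*^2\,,\qquad\qquad E\doteq\int_{t_-}^{t_+} m\,dt .$$
Here $E>0$, since otherwise the two curves would coincide. From $|v|_*^2=1+O(|r|+|\delta|)$ we get
\begin{equation}\label{m}
m\,=\,2-2\,\omega\cdot v+O(|r|+|\delta|),\qquad\qquad
\omega\cdot v\,=\,|(1,\vp')|_*\,\dot x+\omega_2\,\dot r .
\end{equation}
The integral of $|(1,\vp')|_*\,\dot x$ equals $L^*$. Using $L\leq L^*$ and (\ref{del}), we conclude
\begin{equation}\label{len}
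E~\leq~-2\int\omega_2(x)\,\dot r\,dt+C\int|r|\,dt .
\end{equation}
Note that $\omega_2$ is a smooth function of $(x,\vp,\psi,\vp')$, which reduces to
$\vp'/\sqrt{1+\vp'^2}$ when the first three arguments vanish. Hence, for $x\neq0$,
\begin{equation}\label{om}
\omega_2'(x)\,=\,(1+o(1))\,\vp''(x)+O(1).
\end{equation}
Moreover, $\dot r=(-\vp',1)\cdot(v-\tau)$ and $\omega=(1,0)+o(1)$. Together with (\ref{m}), this implies
\begin{equation}\label{kin}
|\dot r|\leq(1+o(1))\sqrt m,\qquad 1-\dot x=\frac m2+o(1),\qquad
|x(t)-t|\leq\frac E2+o(1)\,|t| .
\end{equation}

\step{3} Define $\rho$, $D$, $R$ and the function $\ell$ by
\begin{equation}\label{R}
E=\rho^{2a-1},\qquad D=\int|t|^b\,r^2\,dt,\qquad R^{w+1}=\rho^{w+1}+D,\qquad\ell(t)=|t|+R .
\end{equation}
Then $0<\rho\leq R=o(1)$, $E\leq R^2$, and $\int\dot r^2\,dt\leq 2R^{2a-1}$. Since
$\int_R^{2R}r^2\,dt\leq R^{-b}D\leq R^{2a+1}$, at some point of $[R,2R]$ we have $|r|\leq R^a$. By the
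bound on $\dot r$, it follows that $|r|\leq CR^a$ on $[-R,R]$. Therefore
\begin{equation}\label{L2}
\int\ell^b\,r^2\,dt~\leq~CR^{w+1}.
\end{equation}
Integrating the derivative of $\ell^{b/2}r^2$ and using the Cauchy--Schwarz inequality, we find
\begin{equation}\label{sup}
\sup_t\,\ell^{b/2}r^2~\leq~CR^{-1-b/2}\int\ell^br^2\,dt
+2\Bigl(\int\ell^br^2\,dt\Bigr)^{1/2}\Bigl(\int\dot r^2\,dt\Bigr)^{1/2}~\leq~CR^{2a+b/2}.
\end{equation}
In particular, $|r|\leq CR^a$ everywhere. Since $b>1$, from (\ref{del}) and (\ref{L2}) it follows that
\begin{equation}\label{del2}
|\delta|~\leq~CR^{(w+1)/2}\,\ell^{(1-b)/2}~\leq~CR^{a+1}.
\end{equation}
Recalling (\ref{phi}), (\ref{psip}) and (\ref{kin}), we thus have
\begin{equation}\label{box}
\begin{array}{c}
x=t+o(1)\,\ell,\qquad\qquad\vp(x)=\vp_0(t)+o(1)\,\ell^a,\\[2mm]
|\vp(x)|+|r|\leq C\ell^a,\qquad\qquad|\psi(x)|+|\delta|\leq C\ell^{a+1}.
\end{array}
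\end{equation}

\step{4} We now use the endpoint constraint. The function $p(x(t))\cdot\delta(t)$ vanishes at
$t_\pm$. Differentiating it with the help of (\ref{abn}), we obtain
\begin{equation}\label{id}
\int W\,\dot x\,dt=0,\qquad
W\doteq p(x)\Bigl[A(x,\vp+r,\psi+\delta)-A(x,\vp,\psi)-A_z(x,\vp,\psi)\,\delta\Bigr].
\end{equation}
We claim that this implies
\begin{equation}\label{con}
\int W_0\bigl(t,r(t)\bigr)\,dt~=~o(1)\,R^{w+1},
\end{equation}
where
$$W_0(t,r)\,\doteq\,r^2\int_0^1(1-s)\,P_{yy}\bigl(t,\vp_0(t)+sr\bigr)\,ds\,=\,
\left\{\begin{array}{ll}t^{3/2}r^2+\frac13r^3&\hbox{in case (C),}\\[2mm]
\frac14r^2\bigl(r+2\vp_0(t)\bigr)^2\quad&\hbox{in case (B).}\end{array}\right.$$

Indeed, $W$ is the sum of the linear term $pA_y\,r$ and of the second order Taylor remainder, in the
variables $(y,z)$, of the function
$$p(x)A\,=\,P+\widetilde G,\qquad\qquad\widetilde G\doteq G+\bigl(p(x)-e_1\bigr)A .$$
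The linear term vanishes, except in case (C) when $x<0$. By (\ref{kin}) this requires
$t\leq E\leq R^2$. Hence its contribution is at most $CR^2\cdot R^3\cdot R^{3/2}=o(1)R^{11/2}$.

By (\ref{box}) and the homogeneity of $P_{yy}$, the remainder of $P$ equals $W_0+o(1)\,\ell^br^2$.

On the segment joining $(x,\vp,\psi)$ with $(x,y,z)$, the bounds (\ref{psip}) and (\ref{box}) give
$$|\widetilde G_{yy}|\leq C\ell^{b+1/2},\qquad|\widetilde G_{yz}|\leq C\ell^{b-1/2},
\qquad|\widetilde G_{zz}|\leq C\ell^{b-3/2}.$$
By (\ref{L2}) and (\ref{del2}), the remainder of $\widetilde G$ contributes at most
$$C\int\bigl(\ell^{b+1/2}r^2+\ell^{b-3/2}|\delta|^2\bigr)\,dt~\leq~
CR^{w+1}\Bigl(o(1)+\int_{t_-}^{t_+}|t|^{-1/2}dt\Bigr)~=~o(1)\,R^{w+1}.$$

So far we have shown that $\int W_0\,\dot x\,dt=o(1)R^{w+1}$. It remains to replace $\dot x$ by $1$.
This is where loops and backward motion are controlled, by an estimate in the spirit of \cite{LS}.
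Since $|W_0|\leq C\ell^br^2$ and $\ell=o(1)$, from (\ref{kin}), (\ref{L2}) and (\ref{sup}) we obtain
$$\int|W_0|\,|1-\dot x|\,dt~\leq~o(1)R^{w+1}+CE\,\sup_t\ell^br^2
~\leq~o(1)\bigl(R^{w+1}+R^{4a-1+b/2}\bigr).$$
The last exponent is $23/4>w+1$ in case (C), and $9=w+1$ in case (B). This proves (\ref{con}).

\step{5} Consider case (C), where $E=\rho^2$. Here $W_0$ changes sign, and its positive and negative
parts scale in the same way, so we need to keep track of the constants. Since $r(0)=0$, by (\ref{kin}) we have
\begin{equation}\label{rt}
|r(t)|\,\leq\,\bar\rho\,\sqrt t,\qquad\hbox{for some constant}~~\bar\rho=(1+o(1))\,\rho .
\end{equation}

The length inequality yields a lower bound on $D$. Let $t_1\doteq\min\{\rho^{3/2},t_+\}$. Since
$|\omega_2(x(t))|\leq C\sqrt t$, one has
$$\int_0^{t_1}|\omega_2\,\dot r|\,dt+\bigl|\omega_2(x(t_1))\,r(t_1)\bigr|~\leq~C\rho\,t_1~=~o(1)\,\rho^2 .$$
For $t_1<t\leq t_+$, (\ref{kin}) gives $x=(1+o(1))\,t$, and then (\ref{om}) gives
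$\omega_2'(x)=\bigl(\frac34+o(1)\bigr)t^{-1/2}$. We integrate by parts in (\ref{len}) over $[t_1,t_+]$.
Using $|\dot x|\leq 1+o(1)$ and $t_+=o(1)$, we get
$$\rho^2~\leq~\Bigl(\frac32+o(1)\Bigr)\int_0^\infty t^{-1/2}|r|\,dt .$$
Use (\ref{rt}) for $t\leq\rho/4$, and the Cauchy--Schwarz inequality for $t\geq\rho/4$. Since
$\int_{\rho/4}^\infty t^{-5/2}dt=\frac{16}3\rho^{-3/2}$, this yields
$$\Bigl(\frac23-\frac14+o(1)\Bigr)\rho^2~\leq~\Bigl(\frac{16}3\,\rho^{-3/2}\,D\Bigr)^{1/2}.$$
Hence, for $\ve$ small,
\begin{equation}\label{low}
D~\geq~\Bigl(\frac{25}{768}+o(1)\Bigr)\rho^{11/2}~>~\frac{\rho^{11/2}}{31}\,.
\end{equation}

The endpoint constraint yields an upper bound. By (\ref{low}) we have $R^{11/2}\leq 32D$, so
(\ref{con}) implies $(3+o(1))D\leq\int|r|^3dt$. Subtracting $2D$ and using (\ref{rt}), we find
$$(1+o(1))\,D~\leq~\int_0^\infty r^2\bigl(|r|-2t^{3/2}\bigr)\,dt
~\leq~\bar\rho^{\,2}\int_0^{\bar\rho/2}t^{3/2}(\bar\rho-2t)\,dt~=~\frac{\bar\rho^{\,11/2}}{35\sqrt2}\,.$$
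Since $35\sqrt2>49$, for $\ve$ small this gives $D<\rho^{11/2}/49$, in contradiction with (\ref{low}).

\step{6} Finally, consider case (B), where $E=\rho^3$. By (\ref{om}) the function $\omega_2$ is
Lipschitz. Integrating by parts in (\ref{len}) we get $\rho^3\leq C\int|r|\,dt$. The rescaled functions
$\tilde r(s)\doteq R^{-2}r(Rs)$ are uniformly bounded, with derivatives bounded in $L^2$. By
(\ref{con}) and (\ref{R}), they satisfy
\begin{equation}\label{resc}
\int\tilde r^2(\tilde r+2\vp_0)^2\,ds\,\to\,0,\qquad\qquad
1~\leq~C\Bigl(\int|\tilde r|\,ds\Bigr)^3+\int s^4\,\tilde r^2\,ds .
\end{equation}
Choose $K$, independent of $\ve$, such that $|\tilde r|\leq K^2$. For $|s|\geq K$ we have
$|\tilde r+2\vp_0|\geq s^2$. The first relation in (\ref{resc}) thus implies
$\int_{|s|\geq K}s^4\tilde r^2\,ds\to 0$, and hence also $\int_{|s|\geq K}|\tilde r|\,ds\to 0$.

Along a subsequence, $\tilde r$ converges locally uniformly to a continuous function which vanishes for
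$|s|\geq K$, and at every point equals either $0$ or $-2\vp_0(s)$. Since $\vp_0(s)\neq 0$ for $s\neq 0$,
this limit is identically zero. Both integrals in the second relation of (\ref{resc}) therefore tend to
zero. This contradiction completes the proof of Proposition~\ref{p:1}.
\eop

\end{document}
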